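\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\renewcommand{\k}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathcal O}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\UU}{\mathcal U}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
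\newcommand{\Dqc}{D_{\mathrm{qc}}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\title[Mirrors of symmetric powers of punctured spheres]
{Classification of the mirrors of the symmetric powers of punctured spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V_{n,k}$ be the $n$th symmetric power of the sphere with $n+k+1$
punctures, graded by a complex volume form. For all $n,k\ge1$ we find all
separated schemes of finite type whose derived category of coherent sheaves
is the wrapped Fukaya category of $V_{n,k}$. They exist for only one grading,
up to renumbering the punctures, and their isomorphism classes correspond
bijectively to the triangulations of $\Delta_n\times\Delta_{k-1}$ modulo
permutations of the vertices of the two factors. Non-regular triangulations
are included. To treat them we prove that all small toric resolutions of
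$X_1\cdots X_{n+1}=V_1\cdots V_k$ are derived equivalent, even those which
are not connected by flops.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivating examples}

For $n,k\ge1$ consider the Weinstein manifold
\[V_{n,k}=\Sym^n\bigl(\P^1_{\mathbb C}\setminus
\{x_1,\ldots,x_{n+1},v_1,\ldots,v_k\}\bigr),\]
the complement of $n+k+1$ generic hyperplanes in $\P^n_{\mathbb C}$. By a
\emph{grading} of $V_{n,k}$ we mean a homotopy class of trivializations of
its canonical bundle. We write $\eta_0$ for the grading in which the Reeb
orbits around the $x_i$ have degree $0$ and those around the $v_j$ have
degree $2$. A \emph{mirror} of $V_{n,k}$ is a separated scheme $Z$ of finite
type for which there is a quasi-equivalence
\begin{equation}\label{hms}
\WW(V_{n,k},\eta)\simeq D^b\Coh(Z)
\end{equation}
for some grading $\eta$.

A mirror of $V_{1,k}$ is a chain of rational curves with $k$ nodes and two
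affine ends. Lekili and Polishchuk \cite{LP2} generalized this chain to a
scheme $\ZZ_{n,k}$, the fiber over $V_1=\ldots=V_k=0$ of one particular
small toric resolution of
\begin{equation}\label{sing}
X_1\cdots X_{n+1}=V_1\cdots V_k.
\end{equation}
They conjectured that $\ZZ_{n,k}$ is a mirror for $\eta_0$, and their main
theorem establishes this for $n\le2$. The case $k=1$ is in \cite{LP1}.

The singularity \eqref{sing} has a small resolution for every triangulation
of $\Delta_n\times\Delta_{k-1}$, and the fiber depends on the choice. For
example, the compact component of $\ZZ_{2,3}$ is $\P^1\times\P^1$, while
another resolution gives a del Pezzo surface of degree $6$. For
$(n,k)=(2,6)$ and $(3,4)$ some resolutions are not projective (see
\cite{Sa}). For $n=4$ and large $k$ there are triangulations which are not
connected by flips \cite{Liu}, so that flops give no comparison between the
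resolutions. This raises two questions: which of these fibers are mirrors,
and are there mirrors of any other kind?

\subsection{Formulation of the main result}

Let $\tau$ be a triangulation of $\Pi=\Delta_n\times\Delta_{k-1}$ with no new
vertices. Let $\YY_\tau$ be the corresponding resolution of \eqref{sing}, and
let $\ZZ_\tau\subset\YY_\tau$ be the zero scheme of $V_1,\ldots,V_k$ (see
Sec.\ \ref{toric-sec}).

\begin{thm}\label{main}
Let $n,k\ge1$ and let $\k$ be a field.

\noindent
(i) For every triangulation $\tau$ of $\Pi$ one has
$\WW(V_{n,k},\eta_0)\simeq D^b\Coh(\ZZ_\tau)$.

\noindent
(ii) Conversely, let $\k$ be algebraically closed, and suppose that
\eqref{hms} holds for a grading $\eta$ and a separated scheme $Z$ of finite
type over $\k$. Then $\eta=\eta_0$ after renumbering the punctures, and
$Z\simeq\ZZ_\tau$ for some $\tau$.

\noindent
(iii) The schemes $\ZZ_\tau$ and $\ZZ_{\tau'}$ are isomorphic if and only if
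$\tau$ and $\tau'$ lie in one orbit of $S_{n+1}\times S_k$. The scheme
$\ZZ_\tau$ is quasi-projective if and only if $\tau$ is regular.
\end{thm}

In (ii) we do not assume that $Z$ is reduced, or quasi-projective, or that it
carries a torus action. By the theorem, $V_{1,k}$ and $V_{n,1}$ have unique
mirrors. Combining it with the combinatorial results of \cite{Sa}, we see
that the mirrors of $V_{2,k}$ correspond to the tilings of a triangle of side
$k$ by lozenges and upward unit triangles, up to symmetry. Thus the running
example $V_{2,4}$ of \cite{LP2} has exactly $35$ mirrors.

Part (i) rests on the following case of the Bondal--Orlov--Kawamata
conjecture without projectivity.

\begin{thm}\label{dk}
For any triangulations $\tau,\tau'$ of $\Pi$ there is a
$\k[V_1,\ldots,V_k]$-linear quasi-equivalence
$D^b\Coh(\YY_\tau)\simeq D^b\Coh(\YY_{\tau'})$. It induces a
quasi-equivalence $D^b\Coh(\ZZ_\tau)\simeq D^b\Coh(\ZZ_{\tau'})$.
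\end{thm}

For regular triangulations this follows from the work of Kawamata \cite{Ka},
or from the theory of windows \cite{HL}, \cite{BFK}, by crossing one wall at
a time. We use a different move, the pulling of a vertex, and construct an
explicit window for it.

For the staircase triangulation, part (i) is the first equivalence in
\cite[Conj.\ 1.2.1]{LP2}. We give a full proof, since the rest of the paper
uses its multigraded form. As in \cite{LP2}, the symplectic input is the
computation of a partially wrapped category in \cite{Au}, \cite{LP1}; see
\cite{LLM1}, \cite{LLLM} for its extension to other arrangements. Mirrors
attached to regular subdivisions were constructed by other methods for very
affine hypersurfaces in \cite{GS} and, with a $\Z/2$-grading, for complete
intersections in tori in \cite{MSZ}.

Our line bundles are Thomsen's Frobenius summands \cite{Th}, and the cubical
resolution in Sec.\ \ref{pull-sec} is modeled on the cellular resolutions of
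\cite{Bo}, \cite{HHL}. The sign combinatorics in Sec.\ \ref{stair-sec} is an
instance of the patchworking of oriented matroids \cite{CLY}. The proof of
(ii) starts from the reconstruction of a scheme from point objects \cite{BO},
and from Rouquier's principle that connected groups of autoequivalences act
geometrically \cite{Ro2}.

We do not treat mirrors which are stacks, or gradings which come only from a
trivialization of the square of the canonical bundle.

\subsection{Description of the toric varieties}\label{toric-sec}

Set $r=n+1$ and $N=r+k$. Let $H$ be the lattice with generators
$x_1,\ldots,x_r,v_1,\ldots,v_k$ and relation $\sum x_i=\sum v_j$, and let $T$
be the torus with character lattice $H$. For
$\rho=(i,j)\in[1,r]\times[1,k]$ let $\omega_\rho\in H^\vee$ be equal to $1$
on $x_i$ and $v_j$, and to $0$ on the other generators. We say that $\rho$
lies in \emph{row} $i$ and \emph{column} $j$. The $\omega_\rho$ are the
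vertices of $\Pi$. We identify a simplex with its set of vertices. The
vertices of every maximal simplex form a basis of $H^\vee$.

The cones over the simplices of $\tau$ define a smooth toric variety
$\YY_\tau$, proper over the hypersurface \eqref{sing}. We denote its
invariant divisors by $D_\rho$ and its affine charts by $\UU_\sigma$. For a
maximal simplex $\sigma$, the chart $\UU_\sigma$ has coordinates $y_\rho$,
$\rho\in\sigma$. The function $X_i$ is the product of the coordinates in row
$i$, and $V_j$ is the product of those in column $j$. Hence
$\YY_\tau\to\A^k_V$ is flat, and $\ZZ_\tau$ is the reduced union of the
orbits whose simplices meet every column. It is proper over $\A^r_X$, and its
dualizing sheaf has a $T$-invariant trivialization. We write
$\ZZ_\sigma=\{V_1=\ldots=V_k=0\}\subset\UU_\sigma$.

The \emph{staircase triangulation} $\tau_0$ consists of the chains in the
poset $[1,r]\times[1,k]$. One has $\ZZ_{\tau_0}\simeq\ZZ_{n,k}$ by
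\cite[Sec.\ 2.4]{LP2}.

\medskip
\noindent
{\it Conventions}. Categories and equivalences are $\k$-linear and dg (or
$A_\infty$). Fukaya categories are triangulated and split-closed, and
``generate'' allows taking direct summands. Modules are right modules.
Congruences are modulo $2$, and $\one=(1,\ldots,1)$.

\section{Preliminaries}

\subsection{Multigradings}\label{grading-sec}

We order the punctures as
$(p_1,\ldots,p_N)=(v_k,\ldots,v_1,x_1,\ldots,x_r)$. The group $H_1(V_{n,k})$
is identified with $H$ so that the boundary loops are
\[(\ell_1,\ldots,\ell_N)=(-v_k,\ldots,-v_1,x_1,\ldots,x_r).\]
Any $N-1$ of them form a basis.

Let $\GG$ be a dg algebra with an additional grading by $H$, called the
\emph{weight}. For $\xi\in H^\vee$, the \emph{regrading} $\GG_\xi$ is
obtained by adding $2\xi(h)$ to the degree of elements of weight $h$. Floer
complexes of contractible Lagrangians acquire weights once the Lagrangians
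are lifted to the universal abelian cover. The gradings of $V_{n,k}$ form an
$H^\vee$-torsor $\{\eta_\xi\}$, and replacing $\eta_0$ by $\eta_\xi$ regrades
the Floer complexes by $\xi$ (see \cite[Sec.\ 2.2, 3.1]{LP2}). So a grading
is determined by the degrees $d_1,\ldots,d_N$ of the orbits around the
punctures, which can be any even integers with sum $2k$. We use the subscript
$\infty$ for the grading with degrees $(0,\ldots,0,2k)$ and for the
corresponding regrading.

\subsection{Toric cohomology}

For a simplicial complex $\Sigma$ on the set $[1,r]\times[1,k]$, consider the
points of $\A^{rk}$ whose set of vanishing coordinates belongs to $\Sigma$.
Let $\YY_\Sigma$ be the stack quotient of this open set by
$\ker(\G_m^{rk}\to T)$. For a triangulation this is the variety defined
above. For $D=\sum m_\rho D_\rho$ one has
\begin{equation}\label{linecoh}
H^i(\YY_\Sigma,\OO(D))^T=\widetilde H^{i-1}(\Sigma|_E,\k),\qquad
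E=\{\rho\mid m_\rho<0\},
\end{equation}
where $\Sigma|_E$ is the induced subcomplex. This is compatible with
restriction to subcomplexes of $\Sigma$. It is the \v Cech computation of
\cite[Thm.\ 9.1.3]{CLS}, which applies to any $\Sigma$.

\begin{lem}\label{strata}
Let $\QQ\subset\tau$ be closed under passing to larger simplices, and let
$W\subset\YY_\tau$ be the reduced union of the corresponding orbits. The
weight $\lambda$ part of $H^*(W,\OO_W)$ vanishes unless $\lambda\ge0$ on
$\Pi$. In that case it is the cohomology of the poset
$\QQ_\lambda=\{\sigma\in\QQ\mid\lambda|_\sigma=0\}$.
\end{lem}

\begin{proof}
Let $W_\sigma$ be the closure of the orbit of $\sigma$. The sheaf $\OO_W$ is
resolved by the complex whose $p$th term is the product of the
$\OO_{W_{\sigma_p}}$ over chains
$\sigma_0\subsetneq\ldots\subsetneq\sigma_p$ in $\QQ$. Indeed, over a chart
and in a fixed weight, this is the cochain complex of a poset which is empty
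or has a greatest element. The fan of $W_\sigma$ has convex support, so
$\OO_{W_\sigma}$ has no higher cohomology \cite[Thm.\ 9.2.3]{CLS}. The
weights of its sections are the $\lambda$ which vanish on $\sigma$ and are
nonnegative on $\Pi$.
\end{proof}

\subsection{Cohomology operators}\label{operators-sec}

We use the following facts about complete local rings with residue field $\k$
(see \cite[Sec.\ 6, 8, 9]{Av}, \cite{AS}).
\begin{itemize}
\item If $\Ext^*(\k,\k)$ has polynomial growth, the ring is a complete
intersection (Gulliksen).
\item The equations of a complete intersection define central operators of
degree $2$ on its derived category. The $\Ext^*$ between bounded coherent
complexes is finitely generated over them (Gulliksen, Eisenbud).
\item For a minimal presentation $\k[[y_1,\ldots,y_e]]/(f_1,\ldots,f_c)$ of a
complete intersection, the Koszul homology of $y_1,\ldots,y_e$ is an exterior
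algebra on the $f_b$. Moreover, $\operatorname{Tor}_*(\k,\k)$ is the tensor
product of an exterior algebra on the $y_a$ in degree $1$ and a divided power
algebra on the $f_b$ in degree $2$ (Tate).
\end{itemize}

On $\ZZ_\tau$ the operators of the equations $V_j$ are globally defined
Hochschild classes $U_j$, of degree $2$ and weight $-v_j$. They become the
coordinates $U_j$ under the equivalence of \cite{Is} with matrix
factorizations of $\sum U_jV_j$. Put
\[(\theta_1,\ldots,\theta_N)=(U_k,\ldots,U_1,X_1,\ldots,X_r),\qquad
R=\k[\theta_1,\ldots,\theta_N],\]
so that $\theta_q$ has weight $\ell_q$. Since $\ZZ_\tau$ is proper over
$\A^r_X$, every $\Ext^*$ in $D^b\Coh(\ZZ_\tau)$ is a finite $R$-module.

\section{A-side}

\subsection{Endomorphism algebra of the generating Lagrangians}

Put $m=N-1$. Let $L_1,\ldots,L_m$ be disjoint arcs, with $L_i$ joining $p_i$
to $p_{i+1}$. Let $\Lambda$ be the stop given by a point of the boundary
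component $p_N$. For an $n$-element set $S\subset[1,m]$ put
$L_S=\prod_{i\in S}L_i$. The arcs in $S$ join the punctures into $N-n$
intervals, the \emph{blocks} of $S$. Let $a_S\in\{0,1\}^N$ be constant on
blocks, different on adjacent blocks, and zero on the last block. We call $S$
\emph{bounded} if $m\notin S$, that is, if its last block is $\{p_N\}$.

For $\delta\in\Z_{\ge0}^N$ the following conditions are equivalent:
\begin{itemize}
\item[(a)] the support of $\delta$ contains no block of $S$;
\item[(b)] every integer vector in the box $[a_S,a_S+\delta]$, read as a
sequence, changes parity at least $N-n-1$ times.
\end{itemize}
Indeed, one unchanged entry in each block gives an alternating subsequence of
length $N-n$, while changing the parity of an entire block decreases the
number of changes.

Define an algebra $A_n$ with idempotents $e_S$ as follows. The morphisms from
$S$ to $S'$ have a basis $[\delta]$, indexed by the $\delta\in\Z^N_{\ge0}$
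which satisfy (a), $\delta_N=0$ and $\delta\equiv a_{S'}-a_S$. The product
$[\delta'][\delta]$ is $[\delta+\delta']$ if this is a basis element, and is
zero otherwise. The weight of $[\delta]$ is
$\frac12\sum_q(\delta+a_S-a_{S'})_q\,\ell_q$. This is one of the algebras of
Ozsv\'ath and Szab\'o \cite{OS}. It is finite over a central polynomial ring.
We use the following known results.

\begin{thm}\label{known}
(i) The $L_S$ generate $\WW(V_{n,k},\Lambda,\eta_\infty)$. Their endomorphism
algebra is quasi-isomorphic, with its weights, to $A_n$ placed in degree $0$.

\noindent
(ii) The algebra $A_n$ has finite global dimension.

\noindent
(iii) Let $L_*$ be the small arc around the stop. The category $\WW(V_{n,k})$
is the split closure of the quotient of $\WW(V_{n,k},\Lambda)$ by the objects
$L_*\times L_{S'}$, where $S'\subset[1,m]$ and $|S'|=n-1$.
\end{thm}

Part (i) is \cite[Thm.\ 1]{Au} and \cite[Thm.\ 3.2.5]{LP1}, in the one-stop
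form of \cite[Sec.\ 3.1]{LP2}; see also \cite{LLM1} and
\cite[Thm.\ 1.2]{LLLM}. The entry $\delta_q$ counts the half-turns of the
Reeb chords around $p_q$. Part (ii) is \cite[Cor.\ 7.8]{LLM2}, and also
follows from the smoothness of partially wrapped categories \cite{GPS}. Part
(iii) is stop removal \cite{GPS}, as used in \cite{LP1}, \cite{LP2}.

\subsection{Localization}

Let $e\in A_n$ be the sum of the bounded idempotents. Let $A_{n-1}$ be the
algebra for $(n-1)$-element sets of the same arcs, and define $e'\in A_{n-1}$
in the same way. For $n=1$ we have $A_0=\k$ and $e'=1$.

\begin{lem}\label{linking}
There is an isomorphism $A_n/A_neA_n\simeq e'A_{n-1}e'$ under which
$L_*\times L_{S'}$ corresponds to a shift of the module $e_{S'}A_{n-1}e'$.
\end{lem}

\begin{proof}
Define a surjection $\varphi:A_n\to e'A_{n-1}e'$ as follows. It kills $e$,
sends $e_S$ to $e_{S\setminus m}$ for $m\in S$, and sends $[\delta]$ to
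$[\delta]$ if the latter is a basis element and to zero otherwise. Suppose
that $m\in S$, and let $\epsilon$ be the indicator vector of the last block
of $S$ with $p_N$ removed. Passing to $S\setminus m$ splits this block into
the support of $\epsilon$ and $\{p_N\}$. So a basis element $[\delta]$ from
$S$ to an unbounded set is killed exactly when $\delta\ge\epsilon$. In that
case $[\delta]=[\delta-\epsilon][\epsilon]$ by (b), and the target of
$[\epsilon]$ is bounded. Hence $\ker\varphi=A_neA_n$.

We compute $\hom(L_S,L_*\times L_{S'})$ by strand diagrams
(\cite[Prop.\ 11]{Au}, \cite[Sec.\ 2]{LP1}). In order to have a stop in each
complementary region of the arcs, add a second stop on the boundary segment
running from $L_*$ to $L_m$. The wrapping of $L_S$ never reaches it, so the
morphisms out of $L_S$ are unchanged. There is exactly one chord from the
arcs $L_i$ to $L_*$, and it starts on $L_m$. Every diagram contains this
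strand, which crosses no other strand. So the complex is zero if
$m\notin S$, and is $\hom(L_{S\setminus m},L_{S'})$ otherwise.

A diagram between the $L_S$ acts on these complexes by zero unless it
contains the identity of $L_m$. In that case it acts through the diagram with
this strand erased. Erasing the strand takes each elementary chord and each
loop to its namesake or to zero, and so induces $\varphi$ on cohomology. Thus
the cohomology of our module is $e_{S'}A_{n-1}e'$.

Finally, this module is cyclic, and hence lies in a single degree. Indeed,
for a basis element $[\delta]$, a puncture outside the support of $\delta$
lies in blocks of the source and of the target with the same number. So if
the source is bounded, then $\delta\ge\epsilon'$, where $\epsilon'$ is the
indicator vector of the last block of $S'$ with $p_N$ removed. Therefore
$[\epsilon']$ is a generator.
\end{proof}

\begin{prop}\label{A-prop}
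The endomorphism algebra of $\bigoplus_SL_S$ in $\WW(V_{n,k},\eta_\infty)$ is
quasi-isomorphic, with its weights, to $R\End_{eA_ne}(A_ne)$.
\end{prop}

\begin{proof}
By Theorem \ref{known}, the partially wrapped category is
$D^b(\operatorname{mod}A_n)$. Every finite $e'A_{n-1}e'$-module has the form
$Me'$ for a finite $A_{n-1}$-module $M$, and $M$ has a finite projective
resolution. So the modules $e_{S'}A_{n-1}e'$ generate
$D^b(\operatorname{mod}e'A_{n-1}e')$. By Lemma \ref{linking}, the objects
$L_*\times L_{S'}$ generate the subcategory of complexes whose cohomology is
killed by $e$. The functor $M\mapsto Me$ identifies the quotient by this
subcategory with $D^b(\operatorname{mod}eA_ne)$ \cite[Thm.\ 3.2]{Mi}. All
these functors respect weights.
\end{proof}

\section{B-side: the staircase triangulation}\label{stair-sec}

\subsection{The complexes $P(a)$}

For $\alpha\in\Z^r$ and $\beta\in\Z^k$ consider the equivariant line bundle
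\begin{equation}\label{M-def}
M(\alpha,\beta)=\OO\Bigl(\sum_{i,j}\fl{(\alpha_i-\beta_j)/2}D_{ij}\Bigr),
\end{equation}
viewed as a sheaf of rational functions. It increases with $\alpha$ and
decreases with $\beta$. Adding $2$ to $\alpha_i$ multiplies it by $X_i^{-1}$,
and adding $2$ to $\beta_j$ multiplies it by $V_j$.

In the rest of this section $\tau=\tau_0$ and $\ZZ=\ZZ_{\tau_0}$. We view
$a\in\Z^N$ as a function on the punctures, and set
\[\alpha_i=a(x_i),\qquad \beta_j=a(v_j)+j,\qquad \beta_0=\alpha_1.\]
We call $a$ \emph{feasible} if $a_1,\ldots,a_N$ changes parity at least $k$
times.

\begin{lem}\label{feasible}
The vector $a$ is feasible if and only if there is a nondecreasing map
$c:[1,k]\to[1,r]$ with $\alpha_{c(j)}\equiv\beta_j$ for all $j$.
\end{lem}

\begin{proof}
Choosing each $c(j)$ as small as possible, we see that $c$ exists if and only
if $\beta_0,\ldots,\beta_k$ has at most as many parity changes as $\alpha$.
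The number of changes in $\beta_0,\ldots,\beta_k$ is $k$ minus the number of
changes in $a(x_1),a(v_1),\ldots,a(v_k)$.
\end{proof}

Let $P(a)$ be the total complex of the $k$-fold complex
\[\bigoplus_{b\in\Z^k,\ b\ge\beta}M(\alpha,b)|_{\ZZ}\,[b_1+\ldots+b_k],\]
whose $j$th differential is induced by the inclusion which lowers $b_j$ by
$1$. Put $I_j=\{i\mid\alpha_i\equiv\beta_j\}$. In a chart, the $j$th
differential is alternately the product of the coordinates $y_{ij}$ with
$i\in I_j$ and the product of those with $i\notin I_j$. Hence $P(a)$ is a
resolution of a shift of $M(\alpha,\beta)|_{Z(a)}$, where $Z(a)$ is the
reduced complete intersection $\bigcap_j\bigcup_{i\in I_j}D_{ij}$.

For $a\le a'$ there is a \emph{canonical map} $P(a)\to P(a')$, given by the
inclusions on the terms with $b\ge\beta'$ and by zero on the others. A
composition of canonical maps is canonical. We have
$P(a+\one)\simeq P(a)[k]$. Adding $2$ to $a_q$ twists and shifts $P(a)$ by
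the weight and the degree of $\theta_q$, and the corresponding canonical map
is $\theta_q$. For $\theta_q=U_j$ this is Eisenbud's construction of the
operator.

\subsection{Computation of morphisms}

\begin{prop}\label{ext}
Let $\delta=a'-a$ and $\mu=\min_q\delta_q$. The space
$\Ext^*_\ZZ(P(a),P(a'))^T$ is zero unless all integer vectors in the box
$[a+\mu\one,a']$ are feasible. In that case it is one-dimensional, and is
spanned by the canonical map $P(a)[k\mu]\simeq P(a+\mu\one)\to P(a')$.
\end{prop}

\begin{proof}
{\bf Step 1: the local computation.} Let $I_j$ refer to $a'$, and replace
$P(a')$ by the sheaf which it resolves. Put $s_j=b_j-\beta'_j$, so that
$s_j\ge-\delta(v_j)$. The term of the complex of local homomorphisms indexed
by $b$ has degree $\sum s_j$. It is $\OO(\sum e_{ij}D_{ij})|_{Z(a')}$, where
\[e_{ij}=\ce{(\delta(x_i)+s_j)/2}\ \text{ for }i\in I_j,\qquad
e_{ij}=\fl{(\delta(x_i)+s_j)/2}\ \text{ for }i\notin I_j.\]
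The only possible invariant section over $\UU_\sigma$, up to a scalar, is the
function $1$. It is a nonzero section exactly when $e_{ij}\ge0$ on $\sigma$
and every column $j$ of $\sigma$ has an entry with $i\in I_j$ and $e_{ij}=0$.
Let $\sigma_j$ be the set of rows in column $j$ of $\sigma$, and put
\[m_j^+=\min_{i\in\sigma_j\cap I_j}\delta(x_i),\qquad
m_j^-=\min\Bigl(\delta(v_j),\min_{i\in\sigma_j\setminus I_j}\delta(x_i)\Bigr),\]
with $\min\emptyset=\infty$. The conditions on $s_j$ become
$s_j\in\{-m_j^+-1,-m_j^+\}$ and $s_j\ge-m_j^-$. The complex of invariant
sections is a tensor product over $j$, and the differentials send $1$ to
$\pm1$. So it is acyclic unless $m_j^+=m_j^-$ for all $j$. In that case it is
$\k$ in degree $-\sum m_j^+$.

{\bf Step 2: cohomology of the $\Ext$ sheaves.} The numbers $m_j^\pm$ can
only increase when $\sigma$ is replaced by a face. So the invariant \v Cech
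complex of the sum of the $\Ext$ sheaves is a direct sum over $\nu\in\Z^k$,
where the summand for $\nu$ consists of the $\sigma$ with $m_j^\pm=\nu_j$ for
all $j$. This summand is zero unless $\nu_j\le\delta(v_j)$ for all $j$.

For such $\nu$ put $\lambda=\sum\delta(x_i)x_i-\sum\nu_jv_j$. Let $\QQ$ be
the set of $\sigma$ such that each $\sigma_j$ meets $I_j$, and also meets the
complement of $I_j$ if $\nu_j<\delta(v_j)$. The condition $m^\pm=\nu$ says
that $\lambda\ge0$ on $\sigma$ and that the face of $\sigma$ on which
$\lambda$ vanishes belongs to $\QQ$. Thus our summand is the weight $\lambda$
part of the \v Cech complex of the sheaf $\OO_W$ of Lemma \ref{strata}. It
can have cohomology only if $\lambda\ge0$ on $\Pi$ and $\lambda$ vanishes
somewhere in every column. This forces
\[\nu_1=\ldots=\nu_k=\min_i\delta(x_i)=\mu.\]
Let $J=\{i\mid\delta(x_i)=\mu\}$. If $J$ is empty there is no cohomology. In
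this case the box contains a vector with all $\alpha_i\not\equiv\beta_1$,
which is not feasible. So assume that $J\ne\emptyset$.

{\bf Step 3: the poset $\QQ_\lambda$.} It consists of the chains in
$J\times[1,k]$ which belong to $\QQ$. Put $i_0=\min J$. Let $i_j$ be the
least $i\in J$ such that $J\cap[i_{j-1},i]$ satisfies the requirement for
column $j$, if there is one. Any $\sigma\in\QQ_\lambda$ has
$\max\sigma_1\ge i_1$. So we can add $J\cap[i_0,i_1]$ to its first column,
and then delete the entries greater than $i_1$ from this column. These are
order-preserving maps comparable with the identity. Repeating this for the
columns $2,\ldots,k$, we see that $\QQ_\lambda$ is contractible if all $i_j$
exist, and is empty otherwise.

A chain in $\QQ_\lambda$ contains the graph of a map $c$ as in Lemma
\ref{feasible} for every vector of the box. Conversely, suppose that some
$i_j$ does not exist. Choose a vector of the box as follows. Give each row
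outside $J$ the parity of the preceding row of $J$, or of $i_0$ if there is
none. Give each column $j$ with $\delta(v_j)>\mu$ the parity opposite to that
of the row $i_{j-1}$, as long as the latter exists. The procedure in the
proof of Lemma \ref{feasible} then fails, so this vector is not feasible.

Thus the local-to-global spectral sequence has at most one nonzero term. It
is present exactly when the box is feasible, and it is spanned by the section
$1$ with $s_j=-\mu$ for all $j$. This section is the class of the canonical
map.
\end{proof}

\subsection{Generation}

Put $P_S=P(a_S)$, and let $\GG=R\End_\ZZ(\bigoplus_SP_S)$, with the weights
given by the action of $T$.

\begin{lem}\label{generation}
The $P_S$ generate $D^b\Coh(\ZZ)$, and those with bounded $S$ generate the
subcategory supported on $X_r=0$. The same holds in the equivariant category
if we allow twists by characters.
\end{lem}

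\begin{proof}
For a nondecreasing $c:[1,k]\to[1,r]$ put $c(0)=1$. Let $Z_c^\circ$ be the
union of the orbits of the chains $\sigma$ with $\max\sigma_j=c(j)$ for all
$j$. These are the simplices lying between the graph of $c$ and the chain
$\bigcup_j[c(j-1),c(j)]\times\{j\}$. So $Z_c^\circ$ is the product of an
affine space and a torus. The $Z_c^\circ$ partition $\ZZ$, and the closure of
$Z_c^\circ$ lies in $\bigcup_{c'\ge c}Z_{c'}^\circ$. The locus $X_r=0$ is the
union of those with $c(k)=r$.

For $a=a_S$, the sequences $\beta_0,\ldots,\beta_k$ and $\alpha$ have the
same number of runs of constant parity. So the maps $c$ in Lemma
\ref{feasible} are those which send each run into the run with the same
number. There is a least such map $c_S$, which sends each run to the first
element of the corresponding run. The runs of $\alpha$ start at the elements
of $\{1\}\cup\operatorname{im}c_S$. It follows that $S\mapsto c_S$ is a
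bijection onto the set of nondecreasing maps, and that $S$ is bounded if and
only if $c_S(k)=r$.

Away from $\bigcup_{c>c_S}Z_c^\circ$, the object $P_S$ is a shifted line
bundle on $Z^\circ_{c_S}$. A line bundle generates the derived category of a
smooth affine variety. The lemma follows by descending induction on $c$.
\end{proof}

\begin{prop}\label{B-prop}
The regrading $\GG_\infty$ is quasi-isomorphic, with its weights, to
$R\End_{eA_ne}(A_ne)$.
\end{prop}

\begin{proof}
Let $h\in\Z^N$ with $h_N=0$. After regrading, the part of
$\Ext^*(P_S,P_{S'})$ of weight $\sum h_q\ell_q$ is
$\Ext^*(P(a_S),P(a_{S'}+2h))^T$. Suppose that $S$ is bounded and that this
space is nonzero. Since $\{p_N\}$ is a block of $S$, Proposition \ref{ext}
and condition (a) give $\mu=\delta_N=0$. So the space lies in degree $0$, and
the canonical map corresponds to the basis element $[\delta]$ of $A_n$. Every
basis element with bounded source occurs, and the products agree. Writing $e$
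also for the bounded idempotent of $\GG$, we obtain
$e\GG_\infty e\simeq eA_ne$ and $\GG_\infty e\simeq A_ne$.

Let $P$ be the sum of the bounded $P_S$. It remains to show that the functor
$\Psi=R\Hom(P,-)$, from $D^b\Coh^T(\ZZ)$ to $H$-graded $e\GG e$-modules, is
fully faithful. Let $E,F$ be objects. Let $E_l$ be the fiber of
$X_r^l:E\to E(lx_r)$, where $(lx_r)$ denotes a twist. The function $X_r$ acts
nilpotently on $P$, so $\Psi E$ is the homotopy colimit of the $\Psi E_l$. By
Lemma \ref{generation}, $E_l$ is generated by twists of $P$. Hence
\[R\Hom(\Psi E,\Psi F)\simeq\operatorname{holim}_lR\Hom(E_l,F)^T.\]
For fixed $i$, the space $\Ext^i(E(lx_r),F)^T$ is the part of weight $-lx_r$
of the finite $\k[X_1,\ldots,X_r]$-module $\Ext^i(E,F)$. It vanishes for
$l\gg0$. So the limit is $R\Hom(E,F)^T$.
\end{proof}

\section{B-side: arbitrary triangulations}\label{pull-sec}

\subsection{A generating set of line bundles}

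Fix a vertex $p=(i_0,j_0)$ of $\Pi$. For $b=(\alpha,\beta)$ and $\rho=(i,j)$
put $b_\rho=\alpha_i-\beta_j$. The \emph{window at $p$} is the set of line
bundles $M(b)$, defined by \eqref{M-def}, with $b_p$ even. It is finite up to
twists by characters.

\begin{prop}\label{window}
For every triangulation $\tau$, the window at $p$ generates
$D^b\Coh(\YY_\tau)$.
\end{prop}

The proof depends on the following lemma.

\begin{lem}\label{cubes}
Let $\sigma,\sigma'\in\tau$, and let $h_\rho$, $\rho\in\sigma'$, be integers
with $h_\rho\ge0$ on $\sigma\cap\sigma'$. Let $K\subset\R^r\times\R^k$ be the
union of the unit lattice cubes, of all dimensions, whose vertices satisfy
\begin{equation}\label{ineq}
b_\rho\le1\quad(\rho\in\sigma),\qquad b_\rho\ge-2h_\rho\quad(\rho\in\sigma').
\end{equation}
Then $K^0=K\cap\{\alpha_{i_0}+\beta_{j_0}=0\}$ has the homology of a point.
\end{lem}

\begin{proof}
Each inequality has the form $y\le y'+c$ for two coordinates $y,y'$.
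Represent it by an arrow $y\to y'$ of length $c$. The arrows from rows to
columns come from $\sigma$, and the others come from $\sigma'$. A simple
directed cycle with more than two arrows would give disjoint faces of
$\sigma$ and $\sigma'$ with the same barycenter, which is impossible in a
triangulation. A cycle with two arrows has length $1+2h_\rho>0$. So all
directed cycles have positive length.

It follows that \eqref{ineq} has an integer solution $b$: take for $y$ the
least length of a path starting at $y$. The arrows for which $b$ gives an
equality form no cycle. Raise the coordinates of $b$ by $1$ one at a time,
raising $y'$ before $y$ for each such arrow. This gives an edge path in $K$
from $b$ to $b+\one$. Its translates form a path $g:\R\to K$ along which all
coordinates tend to $\pm\infty$ as $t\to\pm\infty$.

A real point lies in $K$ if and only if $\ce y\le\fl{y'}+c$ for all arrows.
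Hence $K$ is closed under coordinatewise maximum and minimum. Let $K^+$ and
$K^-$ be the parts of $K$ where $\alpha_{i_0}+\beta_{j_0}\ge0$ and
$\alpha_{i_0}+\beta_{j_0}\le0$. The homotopy $x\mapsto\max(x,g(t))$ contracts
any compact subset of $K$ inside $K$, and any compact subset of $K^+$ inside
$K^+$. The homotopy $x\mapsto\min(x,g(t))$ does the same for $K^-$. So all
three spaces have the homology of a point, and the Mayer--Vietoris sequence
gives the result for $K^0=K^+\cap K^-$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{window}]
Consider the lattice $\{b\mid\alpha_{i_0}+\beta_{j_0}=0\}$. Identify it with
$\Z^{N-1}$ by the coordinates $\alpha_i$ for all $i$, and $-\beta_j$ for
$j\ne j_0$. Each $b_\rho$ is nondecreasing in these coordinates, and
$b_p=2\alpha_{i_0}$ is even.

Fix a maximal simplex $\sigma$, and let $\iota:\UU_\sigma\to\YY_\tau$ be the
inclusion. Form the complex
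\[C=\bigoplus_QM(\min Q)[\dim Q],\]
where $Q$ runs over the unit cubes of $\Z^{N-1}$ whose vertices satisfy
$b_\rho\le1$ for all $\rho\in\sigma$. The differential is the cellular
boundary combined with the inclusions of line bundles. On $\UU_\sigma$ all
these bundles are contained in $\OO$, which gives an augmentation
$C\to\iota_*\OO$.

We claim that it is a quasi-isomorphism. Take sections of weight $h$ over a
chart $\UU_{\sigma'}$, and put $h_\rho=\omega_\rho(h)$. For $C$ we get the
chain complex of the cubes whose vertices satisfy \eqref{ineq}. If
$h_\rho<0$ for some $\rho\in\sigma\cap\sigma'$, both sides are zero.
Otherwise $\iota_*\OO$ gives $\k$, and the union of our cubes is $K^0$. To
see this, note that each cube of $\Z^{N-1}$ is the slice of a unit cube of
$\Z^N$ with the same least and greatest vertices (ordering by $\alpha$ and
$-\beta$), and that it suffices to check \eqref{ineq} at these two vertices.
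The claim now follows from Lemma \ref{cubes}.

So the localizing subcategory generated by the window contains $\iota_*\OO$,
and hence $\iota_*\Dqc(\UU_\sigma)$, for every $\sigma$. By the \v Cech
resolution it is all of $\Dqc(\YY_\tau)$. Thus the window generates the
compact objects.
\end{proof}

\subsection{Pulling a vertex}

Let $\tau^p$ be the triangulation obtained by joining $p$ to the simplices of
$\tau$ which lie in faces of $\Pi$ not containing $p$. Both $\tau$ and
$\tau^p$ are subcomplexes of the abstract simplicial complex
\[\Sigma=\{\sigma\mid\sigma\setminus\{p\}\in\tau\}.\]
So $\YY_\tau$ and $\YY_{\tau^p}$ are open in the stack $\YY_\Sigma$.

\begin{prop}\label{restriction}
For $M(b),M(b')$ in the window at $p$, restriction from $\YY_\Sigma$ to
$\YY_\tau$, and to $\YY_{\tau^p}$, is an isomorphism on
$\Ext^*(M(b),M(b'))$.
\end{prop}

\begin{proof}
The window is closed under twists, so it is enough to consider
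$T$-invariants. Let $E=\{\rho\mid\fl{b'_\rho/2}<\fl{b_\rho/2}\}$. By
\eqref{linecoh}, we have to compare $\tau|_E$ and $\tau^p|_E$ with
$\Sigma|_E$. The integers $\delta_\rho=b'_\rho-b_\rho$ are the values of a
linear function $\delta$ on $\Pi$. We have $\delta_\rho\le-1$ for
$\rho\in E$, and $\delta_\rho\ge-1$ for $\rho\notin E$.

\noindent
{\bf Case $\delta\ge-1$ on $\Pi$.} Then $E$ lies in the face
$\{\delta=-1\}$, which may be empty. This face does not contain $p$, since
$\delta_p$ is even. So the three induced complexes coincide.

\noindent
{\bf Case $\min\delta<-1$.} Let $O\subset\Pi$ be the set of points whose
barycentric coordinate in $\tau$ at some vertex of $E$ is positive. The
linear deformation retraction of $O$ onto $\tau|_E$ preserves
$O\cap\{\delta\le-1\}$. This set lies between the nonempty convex set
$\Pi\cap\{\delta<-1\}$ and its closure, and is star-shaped about any point
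with $\delta<-1$. So $\tau|_E$ is contractible. The same argument applies to
$\tau^p|_E$. Finally, $\Sigma|_E$ is a cone if $p\in E$, and equals $\tau|_E$
otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dk}]
By Propositions \ref{window} and \ref{restriction}, the categories
$\Dqc(\YY_\tau)$ and $\Dqc(\YY_{\tau^p})$ have compact generators whose
endomorphism dg algebras are quasi-isomorphic over $\k[V_1,\ldots,V_k]$. Both
varieties are flat over $\A^k_V$. So base change gives an equivalence
$\Dqc(\ZZ_\tau)\simeq\Dqc(\ZZ_{\tau^p})$ compatible with push-forward to the
total spaces. It preserves $D^b\Coh$, which consists of the objects with
compact push-forward.

Now pull all the vertices of $\Pi$ in a fixed order. We claim that the result
does not depend on $\tau$. Pulling a vertex outside a face $F$ does not
change the triangulation of $F$. So the final triangulation of $F$ is the
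cone, from the last pulled vertex of $F$, over the final triangulations of
the faces of $F$ not containing it. The claim follows by induction on
$\dim F$, and it proves the theorem.
\end{proof}

\section{B-side: arbitrary mirrors}\label{converse-sec}

In this section $\k$ is algebraically closed and uncountable, and $Z$ is a
separated scheme of finite type with an equivalence
\[D^b\Coh(Z)\simeq\Perf(\GG_\xi).\]
We write $G$ for the object corresponding to $\GG_\xi$. By Sec.\
\ref{operators-sec}, the ring $R$, with $\deg\theta_q=d_q$, acts centrally on
this category, and every $\Ext^*$ is a finite $R$-module. No $\theta_q$ is
nilpotent on $G$: apply Proposition \ref{ext} to a $P_S$ for which $\{p_q\}$
is not a block.

\subsection{Finiteness}

\begin{lem}\label{finite}
(i) All $d_q$ are nonnegative. Let $R_0\subset R$ be the part of degree $0$.
Its action on $\OO_Z$ defines a proper morphism $\pi:Z\to\Spec R_0$.

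\noindent
(ii) The scheme $Z$ is a local complete intersection.

\noindent
(iii) An object is perfect if and only if all $\theta_q$ with $d_q>0$ are
nilpotent on it. The iterated cone $G'$ of these operators on $G$ generates
$\Perf(Z)$.
\end{lem}

\begin{proof}
(i) The first assertion holds because $\Ext^*(G,G)$ is bounded below. It
follows that $H^0(Z,F)$ is finite over $R_0$ for every coherent sheaf $F$.
Suppose that $\pi$ is not proper. In a Nagata compactification of $\pi$,
choose an integral curve $\overline C$ which meets both $Z$ and its
complement. Then $C=\overline C\cap Z$ is affine and closed in $Z$, so it is
finite over $\Spec R_0$. Hence $C$ is closed in $\overline C$, a
contradiction.

(ii) For a closed point $z$, the space $\Ext^*(\OO_z,\OO_z)$ is a finite
$R$-module on which $R_0$ acts by scalars. So it has polynomial growth.

(iii) An object $F$ is perfect if and only if $\Ext^*(F,F')$ is bounded for
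all $F'$. By finite generation this is the stated nilpotence. Such an $F$ is
a summand of the iterated cone of large powers of these operators on $F$, and
this cone is generated by $G'$.
\end{proof}

\subsection{The torus action}

\begin{lem}\label{standard}
Let $W$ be a separated scheme of finite type, and let $\Phi$ be an
autoequivalence of $\Dqc(W)$.

\noindent
(i) The closed points $w$ such that $\Phi(\OO_w)\simeq\OO_{w'}$ for some
closed point $w'$ form an open set.

\noindent
(ii) If $\Phi$ permutes the $\OO_w$, then there is an automorphism $g$ of $W$
such that, on affine open sets, $\Phi$ is $g_*$ followed by tensoring with a
line bundle.
\end{lem}

\begin{proof}
(i) Let $\iota:U\to W$ be an affine neighborhood of $w'$. Let $E$ be a
perfect complex generating the complexes supported on $W\setminus U$
\cite[Thm.\ 6.8]{Ro1}. Taking morphisms to $\OO_w$, we see that near $w$ the
perfect complex $\Phi^{-1}E$ is zero and $\Phi^{-1}\OO$ is a line bundle. For
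$w_1$ in such a neighborhood, $\Phi(\OO_{w_1})$ is right orthogonal to $E$.
So it equals $\iota_*F$ for some $F$, and $R\Gamma(U,F)=\k$. Since $U$ is
affine, $F$ is the structure sheaf of a closed point.

(ii) The permutation $g$ of closed points takes the support of a perfect
complex $E$ to that of $\Phi E$. Every closed set is such a support. So $g$
is a homeomorphism, and $\Phi$ induces equivalences
$\Dqc(U)\simeq\Dqc(gU)$ compatible with restriction. As in (i), $\Phi\OO$ is
a line bundle. Taking its endomorphisms gives compatible isomorphisms
$\OO(U)\simeq\OO(gU)$. For affine $U$ the functor is given by the bimodule
$\Phi\OO_U$, which proves the assertion.
\end{proof}

The weights define an action of $T$ on $\GG_\xi$ and on the dg algebra
$R\End(G')$, whose derived category is $\Dqc(Z)$. So we obtain
autoequivalences $\Phi_t$ of $\Dqc(Z)$, for $t\in T(\k)$, which extend the
action on $\Perf(\GG_\xi)$. They are the fibers of an $\OO(T)$-linear
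autoequivalence $\Phi$ of $\Dqc(T\times Z)$.

\begin{prop}\label{action}
There is an action of $T$ on $Z$ such that $\pi$ is equivariant and each
$\Phi_t$ is locally isomorphic to $t_*$. Every nonempty closed invariant
subset of $Z$ contains a fixed point.
\end{prop}

\begin{proof}
Call $(t,z)$ \emph{good} if $\Phi_t(\OO_z)$ is the structure sheaf of a
point, which we then denote by $t\cdot z$. In this case
$\pi(t\cdot z)=t\,\pi(z)$, since $R_0$ acts on $\OO_z$ through $\pi(z)$. By
Lemma \ref{standard}(i), the good pairs form an open subset of $T\times Z$.
It contains $\{1\}\times Z$. Since $\pi$ is proper, the image $B$ of its
complement in $T\times\Spec R_0$ is closed.

Suppose that $(t,z)$ is not good. For $s$ in a dense open subset of $T$ the
pair $(s,z)$ is good, and then $(ts^{-1},s\cdot z)$ is not good. So
$(ts^{-1},s\,\pi(z))\in B$ for these $s$, and hence for all $s$. For $s=t$
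this contradicts the fact that all pairs $(1,z')$ are good.

Thus Lemma \ref{standard}(ii) gives an automorphism of $T\times Z$ over $T$.
The axiom of a group action holds on each fiber $\{(s,t)\}\times Z$, because
$\Phi_s\Phi_t\simeq\Phi_{st}$. These fibers are schematically dense in
$T\times T\times Z$, so it holds identically.

The weights of the generators of $R_0$ are linearly independent, since not
all $d_q$ vanish. So the image of a nonempty closed invariant set under $\pi$
contains the origin. Its fiber over the origin is proper, and we apply
Borel's fixed point theorem.
\end{proof}

From now on we fix $t\in T(\k)$ such that $h\mapsto h(t)$ is injective on
$H$. Weights can then be read off from eigenvalues of $t$. For a fixed point
$z$, the action of $\Phi_t$ on $\Ext^*(\OO_z,\OO_z)$ is the geometric action
of $t$. In particular, the image of $\theta_q$ in this algebra has weight
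$\ell_q$.

\begin{prop}\label{degrees}
Each $d_q$ is equal to $0$ or $2$.
\end{prop}

\begin{proof}
Suppose that $d_q>0$. Let $F$ be the iterated cone on $G$ of all
$\theta_{q'}$ with $q'\ne q$. Distinct monomials of $R$ differ in degree or
in weight, so the annihilator of $\Ext^*(G,G)$ is a monomial ideal. It
contains no power of $\theta_q$, so the support of this module contains the
$\theta_q$-axis. By Nakayama's lemma at the generic point of this axis,
$\theta_q$ is not nilpotent on $F$. Hence $F$ is not perfect. The locus where
it is not perfect is closed and invariant, so it contains a fixed point $z$.

The space $M=\Ext^*(F,\OO_z)$ is infinite-dimensional. The functor $\Phi_t$
acts on it once we choose isomorphisms $\Phi_tF\simeq F$ and
$\Phi_t\OO_z\simeq\OO_z$. Consider the pairs (degree, eigenvalue) which occur
in $M$. Since $M$ is finite over $\k[\theta_q]$, they lie in finitely many
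progressions with step $(d_q,\ell_q(t))$. On the other hand, by Sec.\
\ref{operators-sec}, $M$ is finite over the algebra generated by the central
elements of degree $2$ in $\Ext^*(\OO_z,\OO_z)$. So one of these elements, of
some weight $w$, is not nilpotent on $M$. This gives an infinite progression
with step $(2,w(t))$. Therefore $d_qw=2\ell_q$. Since $\ell_q$ is primitive
and $d_q$ is even, $d_q=2$.
\end{proof}

\subsection{Charts at the fixed points}

In the rest of this section we assume that $\xi=0$. Then
$R_0=\k[X_1,\ldots,X_r]$, and we have an equivalence
$\Dqc(Z)\simeq\Dqc(\ZZ_{\tau_0})$ under which $\Phi_t$ is the geometric
action of $t$ on $\ZZ_{\tau_0}$.

\begin{prop}\label{chart}
For every fixed point $z\in Z$ there is a full-dimensional simplex
$\sigma(z)$ spanned by vertices of $\Pi$, and an equivariant open embedding
$\ZZ_{\sigma(z)}\to Z$ which takes the origin to $z$. It preserves each
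function $X_i$ up to a nonzero scalar. These charts cover $Z$.
\end{prop}

\begin{proof}
Choose a minimal presentation
$\widehat\OO=\k[[y_1,\ldots,y_e]]/(f_1,\ldots,f_c)$ of the completed local
ring at $z$, in which $y_a$ and $f_b$ are eigenvectors of $T$. Denote their
weights by $w_a$ and $\phi_b$.

{\bf Step 1: $e-c=n$ and $\sum w_a=\sum\phi_b$.} Let $E$ be the Koszul
complex of $y_1,\ldots,y_e$. It is a perfect complex supported at $z$, and it
is invariant under $\Phi_t$. The space $\Ext^*(E,E)$ is the tensor product of
the Koszul homology and the exterior algebra on the tangent space. So its
lowest term has degree $-c$ and weight $\sum\phi_b$, and its highest term has
degree $e$ and weight $-\sum w_a$. The $X_i$ are nilpotent on $E$, so the
corresponding perfect complex on $\ZZ_{\tau_0}$ has proper support. Serre
duality on $\ZZ_{\tau_0}$ gives an invariant perfect pairing of degree $n$ on
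$\Ext^*(E,E)$. Both equalities follow.

{\bf Step 2: the $\phi_b$ are distinct elements of $\{v_1,\ldots,v_k\}$.} By
Tate's theorem, the generating series of the characters of
$\Ext^i(\OO_z,\OO_z)$ is
\[\prod_a(1+s\chi^{-w_a})\Big/\prod_b(1-s^2\chi^{-\phi_b}).\]
This $\Ext$ algebra is finite over $\k[U_1,\ldots,U_k]$, so the series
becomes a polynomial after multiplication by $\prod_j(1-s^2\chi^{-v_j})$.
Hence the poles of the rational function
\[\prod_j(1-s^2\chi^{-v_j})\Big/\prod_b(1-s^2\chi^{-\phi_b})\]
of $s$ are among the points $-\chi^{w_a}$. This function is even, and
$\chi^{w_a}\ne-\chi^{w_{a'}}$ in $\Z[H]$. So it has no poles, which proves
the assertion.

Append to $w_1,\ldots,w_e$ those $v_j$ which are not among the $\phi_b$. By
Steps 1 and 2 we obtain a list $w_1,\ldots,w_{n+k}$ with sum
$v_1+\ldots+v_k$. Let $\Gamma\subset H$ be the monoid which it generates. It
contains all $v_j$, since each $f_b$ is a nonzero power series in the $y_a$.

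{\bf Step 3: $\Gamma$ contains all $x_i$.} Let $I$ be the injective hull of
$\OO_z$. By Matlis duality $\Ext^*(I,I)=\widehat\OO$, placed in degree $0$.
We have $\Phi_tI\simeq I$, and the induced action on $\widehat\OO$ is that of
$t$. We will deform $I$ over
\[B=\k[V_1,\ldots,V_k]/(V_1^2,\ldots,V_k^2).\]
Let $\mathcal A$ be the \v Cech dg algebra of endomorphisms of a generating
sum of equivariant line bundles on $\YY_{\tau_0}$. It is an algebra over the
coordinate ring of \eqref{sing}, and it is flat over $\k[V_1,\ldots,V_k]$.
Represent $I$ by a semifree module over $\mathcal A/(V_1,\ldots,V_k)$, and
lift the underlying graded module to a free module over
$\mathcal A\otimes_{\k[V]}B$.

Filter $B$ by monomial ideals with one-dimensional quotients. At each step,
the obstruction to lifting the differential lies in $\Ext^2(I,I)=0$, and the
obstruction to lifting a closed morphism of degree $0$ lies in
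$\Ext^1(I,I)=0$. So $I$ has a lift $\widetilde I$, and the isomorphism
$\Phi_tI\simeq I$ lifts to a homotopy equivalence between $\widetilde I$ and
its translate by $t$. Hence $t$ acts on the ring
$\widetilde\OO=H^0\End(\widetilde I)$, and $X_i\in\widetilde\OO$ is
multiplied by $x_i(t)$.

Since $\Ext^*(I,I)$ lies in degree $0$, the ring $\widetilde\OO$ has a finite
invariant filtration with quotients $V^\epsilon\widehat\OO\simeq\widehat\OO$,
where $\epsilon\in\{0,1\}^k$. In particular
\[X_1\cdots X_r=V_1\cdots V_k\ne0\quad\text{in }\widetilde\OO.\]
So each $X_i$ has a nonzero leading term in some $V^\epsilon\widehat\OO$.
Comparing eigenvalues, we find that $x_i-\sum\epsilon_jv_j$ is the weight of
a monomial in the $y_a$. Thus $x_i\in\Gamma$. Moreover, if no $x_i-v_j$ lies
in $\Gamma$, then $\epsilon=0$, so that $X_i\ne0$ in $\widehat\OO$.

{\bf Step 4: the formal chart.} The $n+k$ elements $w_a$ generate $H$, so
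they form a basis. Each vector of the dual basis is nonnegative on all $x_i$
and $v_j$, and equals $1$ on $\sum x_i=\sum v_j$. So it is one of the
$\omega_\rho$. These vectors span the simplex $\sigma=\sigma(z)$. Since the
weights $w_a$ are independent, each $f_b$ is a multiple of the monomial of
weight $\phi_b$. Hence $\widehat\OO$ is equivariantly isomorphic to the
completion of $\ZZ_\sigma$ at the origin. The function $X_i$ is a multiple of
the monomial of weight $x_i$. By the last assertion of Step 3, it is nonzero
whenever this monomial is nonzero on $\ZZ_\sigma$.

{\bf Step 5: the open chart.} Choose a cocharacter which is positive on all
$w_a$. Then $z$ is an isolated reduced point of its fixed scheme. By
\cite[Sec.\ 1.4]{Dr}, the attractor $Z_z^+$ of $z$ is an affine scheme of
finite type, and $Z_z^+\to Z$ is a monomorphism. The ring $\OO(Z_z^+)$ is
nonnegatively graded, with $\k$ in degree $0$. The attractor contains all
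infinitesimal neighborhoods of $z$, so the completion of this ring is
$\widehat\OO$. Therefore $Z_z^+\simeq\ZZ_\sigma$. The map to $Z$ is \'etale
at the origin. Its \'etale locus is open and invariant, so it is \'etale
everywhere, and is an open embedding.

The complement of the union of the charts is closed and invariant, and has no
fixed points. So it is empty.
\end{proof}

\subsection{Gluing the charts}

In the chart $\ZZ_\sigma$, the orbits are indexed by the faces
$\gamma\subset\sigma$ which meet every column. We call $\gamma$ the
\emph{label} of the orbit. It does not depend on the chart. Indeed, the
vertices of $\gamma$ form a basis of the cocharacter lattice of the
stabilizer $T_\gamma$. Take the class of the cotangent complex of $Z$ at a
point of the orbit, in the representation ring of $T_\gamma$, and add
$\sum\chi^{v_j}$ to it. The result is $\sum\chi^{w_a}$, and its nontrivial
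characters form the basis dual to $\gamma$.

\begin{lem}\label{triangulation}
The simplices $\sigma(z)$ are distinct, and are the maximal simplices of a
triangulation $\tau$ of $\Pi$. Distinct orbits of $Z$ have distinct labels.
\end{lem}

\begin{proof}
Let $\kappa$ be a facet of $\sigma(z)$ which is not contained in the boundary
of $\Pi$. It meets all rows and columns, so it labels a one-dimensional orbit
in the proper scheme $\pi^{-1}(0)$. The other end of this orbit is a fixed
point $z'$, whose chart also contains the orbit. The coordinates on the orbit
in the two charts have opposite weights. So $\sigma(z')$ has $\kappa$ as a
facet and lies on the other side of it. The map
$(z,\kappa)\mapsto(z',\kappa)$ is an involution. Hence the number of $z$ such
that $\sigma(z)$ contains a given generic point of $\Pi$ is a positive
constant.

To compute it, consider the face $\kappa_0=\{r\}\times[1,k]$ of $\Pi$. The
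locus $X_1\cdots X_n\ne0$ in $Z$ is the disjoint union of the orbits labeled
by $\kappa_0$, and these orbits are open. It is derived equivalent to the
same locus in $\ZZ_{\tau_0}$, which is $\G_m^n$. So it is connected, and
there is only one such orbit. If $\sigma(z)\supset\kappa_0$, the closure of
this orbit in the chart of $z$ is $\A^n$, with coordinates $X_1,\ldots,X_n$
and origin $z$. Since $Z$ is separated, there is at most one such $z$. A
generic point near the barycenter of $\kappa_0$ lies only in simplices which
contain $\kappa_0$. So our constant is $1$.

A family of full-dimensional simplices which are matched along their interior
facets, and which cover a generic point once, is a triangulation
\cite[Sec.\ 4.5]{DRS}. This proves the first assertion.

If $z,z',\kappa$ are as above and $\gamma\subset\kappa$, then the orbit with
label $\gamma$ in the chart of $z$ has the orbit with label $\kappa$ in its
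closure. So it also lies in the chart of $z'$. The maximal simplices of
$\tau$ which contain $\gamma$ are connected through facets containing
$\gamma$. This proves the second assertion.
\end{proof}

\begin{prop}\label{gluing}
The scheme $Z$ is isomorphic to $\ZZ_\tau$.
\end{prop}

\begin{proof}
Let $\PP$ be the poset of simplices of $\tau$ which meet every column. We
view it as the space of orbits of $\ZZ_\tau$, so that its open sets are
closed under passing to faces. By Lemma \ref{triangulation}, $Z$ and
$\ZZ_\tau$ are glued from the same charts along the same invariant open
subsets. So they differ by a class in $H^1(\PP,\mathcal T)$, where
$\mathcal T$ is the sheaf of equivariant automorphisms. We show that this
group vanishes.

The weight spaces of $\OO(\ZZ_\gamma)$ have dimension at most one, so an
equivariant automorphism of $\ZZ_\gamma$ rescales the coordinates. The
coordinate $y_\rho$ is zero on $\ZZ_\gamma$ exactly when $\rho$ is the only
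vertex of $\gamma$ in its column. Let $\iota_\rho:\PP_\rho\to\PP$ be the open
set of such $\gamma$. The cocharacters $\omega_\rho$ give an exact sequence
\[1\to\prod_\rho\iota_{\rho!}\,\k^\times\to T(\k)\to\mathcal T\to1,\]
where $\k^\times$ and $T(\k)$ are constant sheaves. So it suffices to show
that $\PP$ and all $\PP\setminus\PP_\rho$ are contractible.

For $\kappa\in\tau$ put $\PP(\kappa)=\{\gamma\in\PP\mid\gamma\supset\kappa\}$.
This poset has the homotopy type of the union of the relative interiors of
its simplices. That union is the intersection of the open star of $\kappa$
with the convex set $\Pi^\circ=\Pi\cap\{v_1>0,\ldots,v_k>0\}$. For
$\kappa=\emptyset$ it is $\Pi^\circ$. Otherwise, homotheties towards an
interior point of $\kappa$ preserve it, and move it into the intersection of
$\Pi^\circ$ with a small ball, which is convex and lies in the star. So
$\PP(\kappa)$ is always contractible.

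For $\rho=(i,j)$, the poset $\PP\setminus\PP_\rho$ is the union of the
$\PP(\{(i',j)\})$ with $i'\ne i$. Every subset of a column is a simplex of
$\tau$, so all intersections of these sets have the form $\PP(\kappa)$. By
the nerve theorem their union is contractible.
\end{proof}

\section{Matching the A-side with the B-side}

\subsection{Proof of Theorem \ref{main}(i) and (ii)}

Propositions \ref{A-prop} and \ref{B-prop} identify the endomorphism algebra
of the generator $\bigoplus L_S$ of $\WW(V_{n,k},\eta_\infty)$ with
$\GG_\infty$, compatibly with weights. Regrading, we get
\begin{equation}\label{all-gradings}
\WW(V_{n,k},\eta_\xi)\simeq\Perf(\GG_\xi)\qquad\text{for all }\xi\in H^\vee.
\end{equation}
For $\xi=0$ the right-hand side is $D^b\Coh(\ZZ_{\tau_0})$ by Lemma
\ref{generation}. Part (i) now follows from Theorem \ref{dk}.

In part (ii) we may replace $\k$ by an uncountable algebraically closed
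extension. Indeed, $D^b\Coh(Z)$ commutes with this extension, since it is
generated by the structure sheaves of the closures of the strata in a
stratification by smooth affine varieties. An isomorphism with $\ZZ_\tau$
over the extension specializes to one over $\k$.

By \eqref{all-gradings} and Proposition \ref{degrees}, all the degrees $d_q$
of $\eta$ are $0$ or $2$. Their sum is $2k$, so after renumbering the
punctures we have $\eta=\eta_0$. We apply \eqref{all-gradings} again with
this numbering and $\xi=0$. Proposition \ref{gluing} then gives
$Z\simeq\ZZ_\tau$. \qed

\subsection{Proof of Theorem \ref{main}(iii)}

By the Cayley trick \cite{Sa}, the simplices of $\tau$ which meet every
column are the cells of a mixed subdivision of $k\Delta_n$. Its vertices
correspond to the irreducible components of $\ZZ_\tau$, and its cells to
their nonempty intersections. The corners of $k\Delta_n$ correspond to the
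affine components. So an isomorphism $\ZZ_\tau\simeq\ZZ_{\tau'}$ gives a
combinatorial isomorphism of the two subdivisions which preserves the set of
corners. After permuting the rows, it fixes each corner.

Every edge of a subdivision is a translate of an edge of $\Delta_n$. From any
vertex other than the $i$th corner there is an edge along which the $i$th
coordinate increases. So the graph distance from a vertex to the $i$th corner
is $k$ minus its $i$th coordinate. It follows that the two subdivisions have
the same cells. By \cite[Thm.\ 2.6]{Sa}, a mixed subdivision of $k\Delta_n$
is determined by its cells up to reordering the summands. So $\tau$ and
$\tau'$ differ by a permutation of the columns. The converse is clear.

If $\tau$ is regular, then $\YY_\tau$ is projective over the hypersurface
\eqref{sing}, so $\ZZ_\tau$ is quasi-projective. Conversely, let
$\mathcal L$ be an ample line bundle on $\ZZ_\tau$. Each interior wall of
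$\tau$ corresponds to a projective line in $\ZZ_\tau$. To a crossing of this
wall we attach the primitive normal in $H$ which is positive on the side
being entered, multiplied by the degree of $\mathcal L$ on the line.

An interior simplex of codimension two corresponds to a smooth complete toric
surface in $\ZZ_\tau$, on which $\mathcal L$ has an equivariant structure. So
the sum of these vectors around such a simplex is zero. The interior of $\Pi$
remains simply connected after removing the simplices of codimension at least
three. Hence the vectors are the jumps of the slope of a continuous function
on $\Pi$ which is linear on each simplex. This function is strictly convex
across each wall, since the degrees are positive. So $\tau$ is regular. \qed

\end{document}
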